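\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\def\a#1{\llbracket{#1}\rrbracket}
\numberwithin{equation}{section}

\title[Stable branch points mod $4$]{Interior branch points that cannot be perturbed away for area minimizing currents mod $4$}
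\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For all $m\geq3$ and $n\geq2$ we find an open set of smooth embedded boundaries in $\RR^{m+n}$ for which every $m$-dimensional area minimizing current mod $4$ has an interior branch point. At this point the tangent cone is a double plane, and the current is not a union of smooth sheets. Branch points of area minimizers therefore cannot, in general, be removed by perturbing the boundary.

The branch point is forced by monodromy, through a mechanism that Fleschler introduced at boundaries of multiplicity $2$. We move this mechanism to the interior, where the role of the boundary is played by the free interface along which the orientation of the current switches.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The generic regularity problem, raised by White in the 1984 problem list \cite{Br}, asks whether the singularities of area minimizers disappear after a perturbation of the data. Some do not. However, the interior singularities known to survive are all conical, in the sense that their tangent cones are themselves singular. This leaves open the case of branch points, the singular points with a planar tangent cone, which are the main difficulty in Almgren's regularity theory. As far as we know, it was not known in any class of area minimizing currents whether an interior branch point can be stable.

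We show that it can, for currents mod $4$, in every dimension $m\geq3$ and every codimension $n\geq2$.

\begin{definition}
Let $T$ be an $m$-dimensional area minimizing current mod $4$. An interior point $q\in\spt T$ is an \emph{essential flat singularity} if some tangent cone at $q$ is a plane with multiplicity, and there is no neighborhood of $q$ in which $\spt T$ is a finite union of smooth $m$-dimensional submanifolds.
\end{definition}

\begin{main}\label{t:main}
Let $m\geq3$ and $n\geq2$. There is a nonempty $C^1$-open set $\mathcal U$ of smooth, closed, embedded, oriented $(m-1)$-dimensional submanifolds of $\RR^{m+n}$ with the following property. If $\Gamma\in\mathcal U$, then every area minimizing current $T$ mod $4$ with boundary $\a{\Gamma}$ has an essential flat singularity $q\notin\Gamma$.

More precisely, $T$ has a unique tangent cone $2\a{\pi}$ at $q$, and there are $c,C,\beta>0$ such that for all small $r$
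\begin{equation}\label{e:rates}
c\,r^{7/4}\leq\sup\{\dist(p,q+\pi):p\in\spt T,\ |p-q|<r\}\leq C\,r^{1+\beta}.
\end{equation}
\end{main}

The modulus is the smallest possible: mod $2$ and mod $3$ a planar tangent cone has multiplicity one, and Allard's theorem \cite{All} applies. The codimension is optimal for this modulus, because a minimizing hypersurface mod $4$ splits locally into two minimizers mod $2$ \cite{Wh79}. We do not settle the corresponding question for integral currents, and we perturb only the boundary, not the ambient metric.

\subsection{Historical overview}
For hypersurfaces, generic regularity in the first singular dimension is due to Hardt and Simon \cite{HS}. Chodosh, Mantoulidis and Schulze \cite{CMS} went beyond that dimension. In arbitrary codimension, White \cite{Wh19} proved that two-dimensional minimizing integral currents are smooth for generic metrics, so their branch points can be removed.

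Liu showed that generic smoothness fails in higher dimension and codimension, for integral currents \cite{Liu1} and mod $2$ \cite{Liu2}. His stable singularities are modeled on singular cones. The classical examples of branch points are complex varieties. Their minimality comes from a calibration, which gives no information once the boundary is moved.

The regularity theory mod $p$ in higher codimension is due to De Lellis, Hirsch, Marchese and Stuvard \cite{DHMS1,DHMS2}, and was refined by De Lellis, Minter and Skorobogatova \cite{DMS}. In codimension one, Minter and Stanbury \cite{MS} have recently excluded immersed branch points mod $p$.

The closest work to ours is Fleschler's \cite{Fl}. He considers two sheets attached to a prescribed boundary of multiplicity $2$, and chooses the remaining data so that the sheets are exchanged along a loop in that boundary. Their conormals vary continuously, so they must collide somewhere, and this produces an essential boundary singularity. We take this idea from \cite{Fl}, together with the function $t\sqrt z$.

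\subsection{Brief description of the example}
Since $2\equiv-2$ mod $4$, a double plane has no preferred orientation. A nearby current consists roughly of two sheets with a common orientation, and this orientation may switch where the sheets meet.

Use coordinates $(z,t,x'')\in\mathbb C\times\RR\times\RR^{m-3}$ on $\RR^m$. Take the two-valued graph of $\pm\delta t\sqrt z$, oriented positively over $\{t>0\}$ and negatively over $\{t<0\}$. Four sheets meet along $\{t=0\}$, so there is no boundary there mod $4$. The two positive sheets are exchanged when $z$ goes around the origin. The set $\mathcal U$ consists of smooth approximations of the boundary of a piece of this graph.

\subsection{Sketch of the proof}
In \cite{Fl} the sheets are held together by the boundary. Here nothing is prescribed in the interior, and the interface may move or become singular.

\textbf{The interface.} The linear problem concerns two-valued functions with a positive and a negative phase. We show that the frequency is at least $1$ at every point where the two phases meet. Branching of the positive phase can reach the interface only at points where the frequency is at least $1+\kappa$, for a fixed $\kappa>0$. Let $\Sigma$ be the set of interface points with frequency at least $1+\kappa$.

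\textbf{The charge.} The monodromy of the positive phase along the interface defines a class in the second cohomology mod $2$ of the complement of $\Sigma$. This class is stable under convergence. If it is nonzero, then $\Sigma$ is nonempty. We prove that it also survives a suitable blowup, provided the frequency is below $2$.

\textbf{Return to the current.} A current close to a charged solution of the linear problem is therefore close to another one at a smaller scale, and it is flatter there. We iterate. The danger is that the frequency drifts up to $2$, where the average of the sheets would hide their separation. An almost monotonicity formula excludes this. The centers converge to the branch point.

\subsection{Main theorems of this work}
For $\beta<2$, let $\cH_\beta$ be the class of charged homogeneous solutions of degree at most $\beta$ in Definition \ref{d:class}. The first theorem concerns the linear problem; its terms are defined in Sections \ref{s:linear} and \ref{s:charge}.

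\begin{main}\label{t:linear}
Let $v$ be a minimizer in $U\subset\RR^m$. Let $O\subset U$ be open and let $r_0>0$ be such that $\overline B_{r_0}(x)\subset U$ and $I_v(x,r_0)\leq\beta<2$ for all $x\in O$. Suppose that a $2$-cycle of charge one bounds a chain in $O$. Then there are $x_j\in O$ and $s_j\to0$ such that the rescalings $v_{x_j,s_j}$ converge to an element of $\cH_\beta$.
\end{main}

The second is an open condition which guarantees a branch point. Closeness is meant in the sense of Definition \ref{d:close}.

\begin{main}\label{t:criterion}
There are $\eps,\bar h>0$, depending only on $m$ and $n$, with the following property. If $h\leq\bar h$ and $(T,h)$ is $\eps$-close to an element of $\cH_{3/2}$, then $T$ has an essential flat singularity $q\in\bC_1$. The tangent cone at $q$ is a unique double plane, and \eqref{e:rates} holds.
\end{main}

\subsection{Basic definitions}
We write points of $\RR^{m+n}$ as $(x,y)\in\RR^m\times\RR^n$, and we let $\bp(x,y)=x$. The symbol $B_r(x)$ denotes a ball in $\RR^m$, and $\bC_r=\{|x|<r,\ |y|<r\}$.

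For currents mod $4$ we refer to \cite[4.2.26]{Fed} and \cite{DHMS2}. We write $\equiv$ for congruence mod $4$, and we always use integer rectifiable representatives with multiplicity at most $2$. A current $T$ is \emph{minimizing} in an open set if $\partial T\equiv0$ there and its mass cannot be decreased by adding a compactly supported cycle mod $4$. Its varifold is then stationary. A sequence of minimizing currents with locally bounded mass subconverges to a minimizing current, both mod $4$ and as measures. A solution of the Plateau problem mod $4$ lies in the convex hull of its boundary.

A \emph{frame} is a triple $F=(q,R,s)$ with $q\in\RR^{m+n}$, $R\in SO(m+n)$ and $s>0$. We let $T_F$ be the image of $T$ under $p\mapsto R(p-q)/s$. Matrices carry the operator norm.

Let $X$ be the union of two copies $X^+$ and $X^-$ of $\RR^n/\{\pm1\}$, glued at the origin. Each copy has the quotient metric, and points $a\in X^+$, $b\in X^-$ have distance $(|a|^2+|b|^2)^{1/2}$. Up to a constant factor in the metric, $\RR^n\times X$ is the space of special $2$-points of \cite{DHMS1}. We denote its distance by $d$. To $u=(g,v)\in\RR^n\times X^\pm$ we associate the $0$-chain
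\[
\a{u}=\pm\big(\a{g+v}+\a{g-v}\big).
\]
This is well defined mod $4$, and it determines $u$. For maps $u=(g,v)$ we put $|u|^2=|g|^2+|v|^2$ and $|Du|^2=|Dg|^2+|Dv|^2$. The graph of $u$, whose slices are $\a{u(x)}$, is denoted by $\mathbf G_u$. We identify $v$ with $(0,v)$. Adding a vector to $u$ means adding it to $g$.

\part{The study of the interface}

\section{Linear problem}\label{s:linear}

If $u=(g,v)$ minimizes the Dirichlet energy, then $g$ is harmonic and $v$ is Dir-minimizing. We call $v:U\to X$ a \emph{minimizer} if $U$ is open and connected, $v$ is Dir-minimizing on compactly contained subdomains, and $v$ is not identically zero. Its frequency is
\[
I_v(x,r)=\frac{r\int_{B_r(x)}|Dv|^2}{\int_{\partial B_r(x)}|v|^2},\qquad I_v(x)=\lim_{r\to0}I_v(x,r).
\]
We use the following known facts. The first two are from \cite{DHMS1}. The third is Almgren's estimate for ordinary two-valued functions \cite{Alm,DS}.

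\begin{theorem}\label{t:known}
\begin{enumerate}[(i)]
\item Dir-minimizing maps are locally H\"older continuous. A sequence of them which is bounded in $L^2_{loc}$ subconverges locally uniformly to a Dir-minimizing map, and the energies converge on interior balls.
\item For a minimizer $v$, the function $I_v(x,\cdot)$ is nondecreasing. It is constant only if $v$ is homogeneous about $x$, and
\[
r\frac{d}{dr}\log\Big(r^{1-m}\int_{\partial B_r(x)}|v|^2\Big)=2I_v(x,r).
\]
In particular $\{v=0\}$ has empty interior.
\item If a minimizer takes its values in only one of $X^\pm$ on a ball, then its zero set in that ball has Hausdorff dimension at most $m-2$.
\end{enumerate}
\end{theorem}

Convergence of minimizers always means locally uniform convergence to a minimizer. Put
\[
v_{x,s}=v(x+s\,\cdot)\big/\sup\nolimits_{B_s(x)}|v|.
\]
These rescalings are precompact under a frequency bound. Their limits for fixed $x$ and $s\to0$, the \emph{blowups}, are homogeneous of degree $I_v(x)$. If $\psi$ is homogeneous, then $I_\psi(x,r)\leq\deg\psi$ everywhere, and its blowups at $x\neq0$ are invariant along $x$.

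Let $\Omega^\pm(v)=\{v\in X^\pm\setminus\{0\}\}$ be the two \emph{phases}. Let $v^\pm$ equal $v$ on $\Omega^\pm$ and $0$ elsewhere. On each phase, $v$ is locally of the form $\pm a$ with $a$ harmonic. Multiplying only one of $v^\pm$ by $1+t\chi$, where $\chi$ is a test function, we obtain
\begin{equation}\label{e:outer}
\Delta|v^\pm|^2=2|Dv^\pm|^2 .
\end{equation}
The \emph{interface} is $\cJ(v)=\overline{\Omega^+}\cap\overline{\Omega^-}$. The two closures cover $U$, so every ball which meets both phases meets $\cJ(v)$.

The first lemma is in the spirit of the clean-up lemma of Caffarelli and Lin \cite{CL}.

\begin{lemma}[Phases do not disappear]\label{l:phases}
Let $v_k\to v$, $x_k\to x\in U$ and $x_k\in\overline{\Omega^-(v_k)}$. Then $x\in\overline{\Omega^-(v)}$, and the same holds for $\Omega^+$. Consequently $\cJ(v_k)\to\cJ(v)$ in the sense of Kuratowski.
\end{lemma}

\begin{proof}
Fix $N_0$, and consider a minimizer and a point $\xi$ with $I(\xi,2r)\leq N_0$. Let $M(r)$ and $M^-(r)$ be the suprema of $|v|$ and $|v^-|$ on $B_r(\xi)$, and let $\vartheta(r)=|\Omega^-\cap B_r(\xi)|/|B_r|$. By Theorem \ref{t:known}(ii) and \eqref{e:outer},
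\[
M(r)\leq C_1M(r/2),\qquad M^-(r/2)^2\leq2^m\vartheta(r)M^-(r)^2,
\]
where $C_1=C_1(m,N_0)$. Choose $\vartheta_0\leq1/4$ with $2^m\vartheta_0C_1^2\leq1$.

There is $\tau>0$ such that $M^-(r)\leq\tau M(r)$ implies $\vartheta(r)\leq\vartheta_0$. Indeed, along a sequence with $M^-(r)/M(r)\to0$, the rescalings subconverge to a minimizer with no negative phase in $B_1$. By Theorem \ref{t:known}(iii) almost every point of $B_1$ is in its positive phase, so $\vartheta(r)\to0$.

Thus $M^-(r)\leq\tau M(r)$ implies $M^-(r/2)\leq\tau M(r/2)$. By induction it implies
\begin{equation}\label{e:thin}
\vartheta(2^{-j}r)\leq1/4\quad\text{for all }j\geq0.
\end{equation}

Now suppose that $\overline B_{3r}(x)$ misses $\overline{\Omega^-(v)}$. We may assume that $x_k\in\Omega^-(v_k)$. Let $\xi_k$ be a nearest point to $x_k$ outside $\Omega^-(v_k)$. Since $\Omega^+(v)$ accumulates at $x$, we have $\xi_k\to x$. The frequencies $I_{v_k}(\xi_k,2r)$ are bounded, and $M^-(r)/M(r)\to0$ at $\xi_k$. So \eqref{e:thin} holds at $\xi_k$ for large $k$. This is impossible, because $\xi_k$ lies on the boundary of a ball contained in $\Omega^-(v_k)$.

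It follows that limits of points of $\cJ(v_k)$ lie in $\cJ(v)$. Conversely, a ball centered on $\cJ(v)$ meets both phases of $v_k$ for large $k$, and hence meets $\cJ(v_k)$.
\end{proof}

Part (a) of the next lemma is an elementary case of the Friedland--Hayman inequality \cite{FH}.

\begin{lemma}\label{l:homogeneous}
Let $\psi$ be a minimizer in $\RR^m$ which is homogeneous of degree $\alpha$ and has both phases.
\begin{enumerate}[(a)]
\item We have $\alpha\geq1$. If $\alpha=1$, the phases are complementary open half-spaces.
\item If $\psi$ is invariant along an $(m-2)$-dimensional subspace, then $\alpha$ is an integer.
\end{enumerate}
In particular, $I_v\geq1$ on $\cJ(v)$ for every minimizer $v$.
\end{lemma}

\begin{proof}
(a) Integrating \eqref{e:outer} gives $\int|D_\tau\psi^\pm|^2=\alpha(\alpha+m-2)\int|\psi^\pm|^2$ on the unit sphere, where $D_\tau$ is the tangential derivative. Choose $c_\pm>0$ so that $\sigma=c_+|\psi^+|-c_-|\psi^-|$ has mean zero on the sphere. Then
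\[
(m-1)\int\sigma^2\leq\int|D_\tau\sigma|^2\leq\alpha(\alpha+m-2)\int\sigma^2 .
\]
So $\alpha\geq1$, and if $\alpha=1$ then $\sigma$ is linear.

(b) Write $\psi=\rho^\alpha f(\theta)$ in polar coordinates on the orthogonal plane. On each component of $\{f\neq0\}$, the map $f$ lifts to a solution of $f''+\alpha^2f=0$ which vanishes at both ends. Each component therefore has length $\pi/\alpha$. Since $\{f=0\}$ has no interior, there are exactly $2\alpha$ components. Adjacent components belong to opposite phases, by Theorem \ref{t:known}(iii). Hence $2\alpha$ is even.

Finally, blowups at a point of $\cJ(v)$ have both phases, by Lemma \ref{l:phases}.
\end{proof}

\begin{lemma}[Frequency gap]\label{l:gap}
There is $\kappa=\kappa(m,n)\in(0,1/2]$ with the following property. If $v$ is a minimizer near $\overline B_r(x)$, with $v(x)=0$, $x\notin\cJ(v)$ and $I_v(x,r)\leq1+\kappa$, then $\dist(x,\cJ(v))\geq\kappa r$.
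\end{lemma}

\begin{proof}
Otherwise there are minimizers $v_j$ with
\[
v_j(0)=0,\qquad I_{v_j}(0,1)\leq1+1/j,\qquad 0<d_j:=\dist(0,\cJ(v_j))<1/j.
\]
The rescalings $\tilde v_j=(v_j)_{0,d_j}$ subconverge to a minimizer $v$ in $\RR^m$ with $v(0)=0$ and $I_v(0,\cdot)\leq1$. In particular $v$ grows at most linearly.

By Lemma \ref{l:phases} there is $\xi\in\cJ(v)$ with $|\xi|=1$. We have $I_v(\xi,\cdot)\geq1$, and linear growth forces equality. By Lemma \ref{l:homogeneous}(a), the phases of $v$ are complementary half-spaces. Since $v(0)=0$, both phases meet $B_{1/2}$. Then $\cJ(\tilde v_j)$ meets $B_{1/2}$ for large $j$, contradicting the choice of $d_j$.
\end{proof}

We fix this $\kappa$ and define
\[
\Sigma(v)=\{x\in\cJ(v):I_v(x)\geq1+\kappa\}.
\]

\begin{corollary}\label{c:sigma}
\begin{enumerate}[(a)]
\item If $v_k\to v$ and $\Sigma(v_k)\ni x_k\to x\in U$, then $x\in\Sigma(v)$.
\item If $\psi$ is homogeneous of degree less than $2$ and invariant along an $(m-2)$-dimensional subspace, then $\Sigma(\psi)=\emptyset$.
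\item The set $\Sigma(v)\cap\{I_v<2\}$ has Hausdorff dimension at most $m-3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Lemma \ref{l:phases} and the monotonicity of the frequency. In (b), a point of $\Sigma(\psi)$ would give $1<\deg\psi<2$, against Lemma \ref{l:homogeneous}(b). Part (c) follows from (a) and (b) by Federer's dimension reduction.
\end{proof}

\section{The charge}\label{s:charge}

All chains in this section have coefficients in $\ZZ_2$. Let $v$ be a minimizer in $U$. Let $Z^+(v)$ be the set of zeros of $v$ outside $\overline{\Omega^-(v)}$, and put
\[
U_1(v)=U\setminus\overline{\Omega^-(v)},\qquad U_2(v)=U\setminus\big(\Sigma(v)\cup Z^+(v)\big).
\]
Then $U_1\cup U_2=U\setminus\Sigma$ and $U_1\cap U_2=\Omega^+$.

\begin{lemma}\label{l:cover}
The sets $U_i(v)$ are open. If $v_k\to v$, then every compact subset of $U_i(v)$ lies in $U_i(v_k)$ for large $k$.
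\end{lemma}

\begin{proof}
For $U_1$ this is Lemma \ref{l:phases}. For $U_2$, in view of Corollary \ref{c:sigma}(a), it suffices to show that a limit $x$ of points $x_k\in Z^+(v_k)$ lies in $\Sigma(v)\cup Z^+(v)$. Openness is the case of a constant sequence.

We have $v(x)=0$, and $x\in\overline{\Omega^+(v)}$ by Lemma \ref{l:phases}. If $x\notin Z^+(v)$, then $x\in\cJ(v)$, so $\dist(x_k,\cJ(v_k))\to0$. For each small fixed $r$, Lemma \ref{l:gap} then gives $I_{v_k}(x_k,r)>1+\kappa$ for large $k$. Hence $x\in\Sigma(v)$.
\end{proof}

The two values of $v$ form a double cover of $\Omega^+$. Let $\mu_v\in H^1(\Omega^+;\ZZ_2)$ be its monodromy.

\begin{definition}
The \emph{charge} of $v$ is the image of $\mu_v$ in $H^2(U\setminus\Sigma(v);\ZZ_2)$ under the Mayer--Vietoris coboundary of the cover $\{U_1,U_2\}$. We say that $v$ is \emph{charged} if this class is nonzero.
\end{definition}

Concretely, subdivide a $2$-cycle $z$ in $U\setminus\Sigma$ as $z_1+z_2$, with $z_i$ in $U_i$. The charge of $z$ is the monodromy of $v$ along $\partial z_1\subset\Omega^+$. Two consequences will be used repeatedly.
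\begin{itemize}
\item If $z$ has charge one, then every chain in $U$ bounded by $z$ meets $\Sigma(v)$.
\item If $v_k\to v$ and $z$ avoids $\Sigma(v)$, then for large $k$ it avoids $\Sigma(v_k)$ and has the same charge for $v_k$ as for $v$. Indeed, by Lemma \ref{l:cover} the same subdivision can be used, and $v_k\to v\neq0$ uniformly on $\partial z_1$.
\end{itemize}

\begin{definition}\label{d:class}
For $\beta<2$, let $\cH_\beta$ be the set of minimizers $\psi$ in $\RR^m$ which are charged, homogeneous of degree at most $\beta$, invariant along some $(m-3)$-dimensional subspace $V$, and normalized by $\sup_{B_1}|\psi|=1$.
\end{definition}

For such a $\psi$, the set $\Sigma(\psi)$ is a nonempty closed cone, invariant along $V$. A blowup at a point outside $V$ has $m-2$ directions of invariance. So Corollary \ref{c:sigma} gives $\Sigma(\psi)=V$. It follows that $\deg\psi\geq1+\kappa$, and that every sphere in $V^\perp$ centered at $0$ has charge one. The same reasoning gives $\Sigma\subset V$ for a limit of elements of $\cH_\beta$, and the stability of the charge then shows that $\cH_\beta$ is compact.

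The main point is that the charge is not lost when we blow up.

\begin{proposition}\label{p:blowup}
Under the assumptions of Theorem \ref{t:linear}, $v$ has a charged blowup at some point of $O$.
\end{proposition}

\begin{proof}
We measure the distance from $\Sigma$ by the scale invariant quantity
\[
\varrho_v(x,s)=\min\{s^{-1}\dist(x,\cJ(v)),1\}+\int_0^1\big(1+\kappa-I_v(x,ts)\big)_+\,dt .
\]
It vanishes exactly when $x\in\Sigma(v)$. By Lemma \ref{l:phases} and dominated convergence, it is continuous in $(v,x)$.

Let $c$ be a $3$-chain in $O$ whose boundary has charge one. We may take $c$ to be a sum of affine simplices, possibly degenerate. Fix a compact neighborhood $O'\subset O$ of its support.

\emph{Step 1: moving a $2$-skeleton away from $\Sigma$.} Consider affine simplices $\sigma\subset O'$ of diameter at most $s$ and dimension at most $2$. We choose points $a_\sigma$ within distance $s$ of their barycenters. We set $\Phi(\sigma)=a_\sigma$ if $\sigma$ is a vertex, and otherwise we let $\Phi(\sigma)$ be the cone with vertex $a_\sigma$ over $\Phi(\partial\sigma)$. Then $\Phi$ commutes with $\partial$, and $\Phi(\sigma)$ lies in the $s$-neighborhood of $\sigma$.

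We claim that there are $\tau_0,\tau_1,\tau_2>0$ such that, for all small $s$, the points can be chosen with
\begin{equation}\label{e:robust}
\varrho_v(\cdot,s)\geq\tau_k\quad\text{on }\Phi(\sigma),\qquad k=\dim\sigma .
\end{equation}
Suppose that this holds in dimensions below $k$ and fails in dimension $k$. Rescale about the barycenters of a sequence of offending simplices, with $s\to0$. In the limit we obtain a minimizer $\tilde v$ in $\RR^m$ with frequency at most $\beta$ everywhere. We also obtain a finite union $P$ of affine $(k-1)$-simplices, disjoint from $\Sigma(\tilde v)$, such that for every $a\in B_1$ the cone from $a$ over $P$ meets $\Sigma(\tilde v)$.

If $k=0$, this says that $B_1\subset\Sigma(\tilde v)$, which is absurd. If $k\geq1$, it says that $B_1$ is contained in the image of
\[
P\times\Sigma(\tilde v)\times[1,\infty)\ni(b,x,t)\longmapsto b+t(x-b).
\]
By Corollary \ref{c:sigma}(c), this image has dimension at most $(k-1)+(m-3)+1<m$. This contradiction proves the claim.

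\emph{Step 2: a small charged cycle.} Take $s$ much smaller than $\dist(\spt\partial c,\Sigma(v))$, and subdivide $c$ into simplices of diameter at most $s$. The $s$-neighborhood of a simplex is convex. Hence $\Phi(\partial c)$ is homologous to $\partial c$ within the $s$-neighborhood of $\spt\partial c$, and it has charge one.

The cycle $\Phi(\partial c)$ is the sum of the cycles $\Phi(\partial\sigma)$ over the $3$-simplices $\sigma$ of $c$. Each of these avoids $\Sigma(v)$, so one of them has charge one. It consists of at most $24$ affine triangles, it lies in a closed ball of radius $2s$ centered on $\spt c$, and $\varrho_v(\cdot,s)\geq\tau_2$ on it.

\emph{Step 3: iteration.} This cycle bounds a cone inside the same ball, to which we apply Step 2 again. If the first scale is small, all the chains stay in $O'$. We obtain scales with $s_{j+1}\leq s_j/2$, a point $x_0\in O'$, and cycles $z_j\subset\overline B_{6s_j}(x_0)$. Each $z_j$ has charge one, consists of at most $24$ triangles, and satisfies $\varrho_v(\cdot,s_j)\geq\tau_2$.

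Along a subsequence, $v_{x_0,s_j}$ converges to a blowup $\psi$, and the vertices of the rescaled cycles converge. On the limit cycle we have $\varrho_\psi(\cdot,1)\geq\tau_2$, so it avoids $\Sigma(\psi)$. By the stability of the charge, it has charge one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:linear}]
Let $\psi$ be the blowup given by Proposition \ref{p:blowup}, and let $V$ be the subspace along which it is invariant. Since $V\subset\Sigma(\psi)$, we have $\dim V\leq m-3$.

Suppose that $\dim V<m-3$. Take an affine cycle of charge one and a cone which it bounds. After a small generic translation, the cone misses $V$. Proposition \ref{p:blowup}, applied in a small neighborhood of the cone, gives a charged blowup of $\psi$ at a point outside $V$. This blowup has one more direction of invariance.

After finitely many steps we reach an element of $\cH_\beta$. By a diagonal argument it is a limit of rescalings $v_{x_j,s_j}$ with $x_j\in O$ and $s_j\to0$.
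\end{proof}

\part{From the linear problem to currents}

\section{Lipschitz approximation}

\begin{definition}
Let $0\leq\eta\leq1/2$. A current $T$ is \emph{$\eta$-flat in $\bC_r$} if it is minimizing there and its restriction to $\bC_r$ satisfies
\[
\spt T\subset\{|y|\leq\eta r\},\qquad\bp_\sharp T\equiv2\a{B_r},\qquad\|T\|(\bC_r)\leq\tfrac94|B_r| .
\]
The \emph{profile} $u_T(x)\in\RR^n\times X$ is defined by $\a{u_T(x)}\equiv\langle T,\bp,x\rangle$ when the slice has this form, and by $u_T(x)=0$ otherwise.
\end{definition}

The function $|y|^2$ is subharmonic on $T$. If $T$ is flat in $\bC_{2r}$ with $\eta\leq1/4$, the mean value inequality \cite{All} therefore gives
\begin{equation}\label{e:height}
\sup_{\spt T\cap\bC_r}|y|^2\leq Cr^{-m}\int_{\bC_{2r}}|y|^2\,d\|T\| .
\end{equation}

\begin{lemma}\label{l:flat}
For every $\theta\in(0,1)$ the following holds when $\eta$ is small enough. Let $T$ be $\eta$-flat in $\bC_1$, and let $F=((x_0,y_0),R,s)$ satisfy
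\[
s\geq\theta,\qquad|x_0|+s\leq1-\theta,\qquad|y_0|+|R-\mathrm{Id}|\leq\eta.
\]
Then $T_F$ is $(4\eta/\theta)$-flat in $\bC_1$.
\end{lemma}

\begin{proof}
The height bound is immediate. Along any sequence with $\eta\to0$, the currents converge to $2\a{B_1}$, both mod $4$ and as measures, and the frames subconverge. This gives the mass bound. By the constancy theorem, the projection of $T_F$ has constant multiplicity mod $4$, and by the convergence this multiplicity is $2$.
\end{proof}

Let $P$ be the orthogonal projection onto the tangent plane of $T$, and let $P^\perp=\mathrm{Id}-P$. Let $e=\tr(P^\perp\bp)=m-\tr(P\bp)$ be the tilt. If $T$ is $\eta$-flat in a cylinder, the first variation along $\chi(x)^2y$ gives $\int e\,d\|T\|\leq C\eta^2$ on smaller cylinders. This bounds the nonoriented excess.

The next statement is the case $p=4$, $Q=2$ of the approximation theorems of \cite{DHMS2}. It combines the strong Lipschitz approximation, in its version for the nonoriented excess, with the harmonic approximation.

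\begin{theorem}[\cite{DHMS2}]\label{t:approx}
There are $\Lambda\geq64$, $\gamma\in(0,1)$ and $\eta_0,C>0$, depending on $m$ and $n$, with the following property. If $T$ is $\eta$-flat in $\bC_\Lambda$ and $\eta\leq\eta_0$, then there are a Lipschitz map $f:B_4\to\RR^n\times X$ and a closed set $K\subset B_4$ such that:
\begin{enumerate}[(i)]
\item $\sup|f|\leq C\eta$, $\operatorname{Lip}f\leq C\eta^\gamma$ and $\int|Df|^2\leq C\eta^2$;
\item $T\equiv\mathbf G_f$ over $K$, and $|B_4\setminus K|+\|T\|\big(\bC_\Lambda\cap\bp^{-1}(B_4\setminus K)\big)\leq C\eta^{2+\gamma}$;
\item there is a Dir-minimizing map $u$ on $B_4$ with $\|d(f,u)\|_{L^2}\leq o(1)\,\eta$, where $o(1)\to0$ as $\eta\to0$, uniformly in $T$.
\end{enumerate}
\end{theorem}

Expanding the area and the tilt of the graph, we deduce that for bounded $\zeta=\zeta(x)$ supported in $B_4$,
\begin{equation}\label{e:taylor}
\int\zeta\,d\|T\|-2\int\zeta\,dx=\frac12\int\zeta e\,d\|T\|+E=\int\zeta|Df|^2\,dx+E',
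\end{equation}
where $|E|+|E'|\leq C\eta^{2+\gamma}\sup|\zeta|$.

We call $(T_k,h_k)$ a \emph{blowup sequence over $U$} if $h_k\to0$ and, whenever $\overline B_r(x)\subset U$, the current $T_k$ is $O(h_k)$-flat in $(x,0)+\bC_r$ for large $k$. We restrict $T_k$ to these cylinders without further mention. We write $(T_k,h_k)\to u$ if $u_{T_k}/h_k\to u$ in $L^2_{loc}(U)$.

\begin{lemma}\label{l:limit}
Let $(T_k,h_k)$ be a blowup sequence over $U$.
\begin{enumerate}[(a)]
\item A subsequence converges to a continuous map $u=(g,v)\in W^{1,2}_{loc}$. For open $U'\Subset U$,
\[
\int_{U'}|Du|^2\leq\liminf_k h_k^{-2}\big(\|T_k\|(\bp^{-1}U')-2|U'|\big).
\]
If the $T_k$ are $O(h_k)$-flat in $\bC_\Lambda$, then $u$ is Dir-minimizing in $B_4$.
\item For $\chi\in C_c(U\times\RR^n)$,
\[
\int\chi(x,y/h_k)\,d\|T_k\|\to\int\big[\chi(x,g+v)+\chi(x,g-v)\big]\,dx .
\]
If $\chi$ is supported over $\Omega^\pm(v)$, then $T_k\big(\chi(x,y/h_k)\,dx^1\wedge\dots\wedge dx^m\big)$ converges to $\pm$ the same limit.
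\item Let $F_k=((x_k,y_k),R_k,s)$, where $x_k\to x_0$, $y_k/h_k\to y_0$ and $(R_k-\mathrm{Id})/h_k\to A$. Let $A_{21}:\RR^m\to\RR^n$ be the lower left block of $A$. Then, over $(U-x_0)/s$,
\[
\big((T_k)_{F_k},h_k\big)\to s^{-1}\big(u(x_0+sx)-y_0\big)+A_{21}x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{t:approx} on small balls. The maps $f_k/h_k$ are bounded in $L^\infty\cap W^{1,2}$, and they agree with $u_{T_k}/h_k$ outside sets of vanishing measure. Part (a) now follows from Theorem \ref{t:approx}(iii), Theorem \ref{t:known}(i) and \eqref{e:taylor}.

Part (b) follows from Theorem \ref{t:approx}(i) and (ii). For the second assertion, note that where the two values of $f_k$ are distinct the multiplicities are $\pm1$, so congruence mod $4$ is equality.

For (c), Lemma \ref{l:flat} shows that the new currents form a blowup sequence. On the supports, the new coordinates satisfy
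\[
x'=\frac{x-x_0}s+o(1),\qquad\frac{y'}{h_k}=\frac{y/h_k-y_0}{s}+A_{21}x'+o(1),
\]
and the horizontal volume form changes by $O(h_k)$. So the limits in (b) are those of the stated map. These limits determine the two values and the phase at every point. They therefore identify every subsequential limit given by (a).
\end{proof}

\section{Almost monotonicity of the frequency}

We use a version of the planar frequency function of Krummel and Wickramasekera \cite{KW}. We give the proof, since their setting is that of integral currents. Let $T$ be flat in $\bC_r$, and let $w=(r^2-|x|^2)_+$. Define
\[
H(r)=\int_{\bC_r}|y|^2w^2\,d\|T\|,\qquad D(r)=\int_{\bC_r}e\,w^3\,d\|T\|,\qquad N_T(r)=\frac{D(r)}{6H(r)} .
\]
We regard $x$ and $y$ as orthogonal vectors of $\RR^{m+n}$. The first variations along $w^3y$ and $|y|^2\nabla w^3$ give
\begin{equation}\label{e:D}
D=6\int w^2\langle Px,y\rangle\,d\|T\|=\frac12\int|y|^2\tr(P\nabla^2w^3)\,d\|T\| .
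\end{equation}
We have $\tr(P\nabla^2w^3)=\Delta w^3+O(r^4e)$. So if $(T_k,h_k)\to u$ near $\overline B_r$ and $u$ does not vanish identically on $B_r$, Lemma \ref{l:limit}(b) gives
\begin{equation}\label{e:Nlimit}
\frac{H(r)}{h_k^2}\to2\int|u|^2w^2,\qquad\frac{H'(r)}{h_k^2}\to8r\int|u|^2w,\qquad N_{T_k}(r)\to\frac{\int|u|^2\Delta w^3}{12\int|u|^2w^2}.
\end{equation}
The convergence is locally uniform in $r$. If $u$ is homogeneous of degree $\alpha$, an integration by parts in $|x|$ shows that the last limit equals $\alpha$. In that case $rH'/H\to m+4+2\alpha$.

Put $r_\Lambda=1/(4\Lambda)$ and $\eta(r)=r^{-1}\sup_{\spt T\cap\bC_r}|y|$.

\begin{proposition}\label{p:frequency}
There is $\eta_1=\eta_1(m,n)>0$ with the following property. Let $0<r_*\leq r_\Lambda$. Suppose that $T$ is $\eta_1$-flat in $\bC_r$ for all $r\in[r_*,1]$, and that
\[
\int_{r_*}^1\eta(r)^\gamma\,\frac{dr}r\leq\eta_1 .
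\]
Suppose also that
\begin{equation}\label{e:top}
H(r_\Lambda)>0,\qquad N_T(r_\Lambda)\leq\tfrac{25}{16},\qquad rH'\leq(m+9)H\ \text{ on }[r_\Lambda,1].
\end{equation}
Then on $[r_*,r_\Lambda]$ we have $H>0$, $N_T\leq13/8$ and $rH'\leq(m+4+\frac72)H$.
\end{proposition}

\begin{proof}
Since $T$ is flat at every intermediate scale, the part of $\spt T\cap\bC_1$ over $B_r$ lies in $\bC_r$. So we may differentiate $H$ and $D$ under the integral sign. Write $\eta=\eta(\Lambda r)$ and $N=N_T$. We use $|P^\perp x|^2\leq e|x|^2$, and $|x|^2=r^2-w$ on the support of $w$.

The first variation along $|y|^2w^2x$ reads
\[
0=\int\Big((m-e)|y|^2w^2+2w^2\langle Px,y\rangle-4|y|^2w\big(r^2-w-|P^\perp x|^2\big)\Big)\,d\|T\| .
\]
Since $H'=4r\int|y|^2w\,d\|T\|$, this and \eqref{e:D} give
\begin{equation}\label{e:H'}
rH'=(m+4)H+\tfrac13D+E_1,\qquad|E_1|\leq Cr^{m+6}\eta^4 .
\end{equation}

Next let $\zeta=\operatorname{div}_{\RR^m}(w^3x)=(m+6)w^3-6r^2w^2$, which has zero integral on $\RR^m$. The first variation along $w^3x$ reads
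\[
0=\int\zeta\,d\|T\|-D+6\int w^2|P^\perp x|^2\,d\|T\| .
\]
We apply \eqref{e:taylor} at scale $r$ to the first term, and use $D'=6r\int ew^2\,d\|T\|$. This gives
\[
rD'=(m+4)D+12\int w^2|P^\perp x|^2\,d\|T\|+E_2,\qquad|E_2|\leq Cr^{m+6}\eta^{2+\gamma}.
\]
Since $\langle Px,y\rangle=-\langle P^\perp x,y\rangle$, \eqref{e:D} and the Cauchy--Schwarz inequality give
\[
D^2\leq36H\int w^2|P^\perp x|^2\,d\|T\|.
\]
Combining the last three formulas with \eqref{e:H'}, we find that wherever $H>0$,
\begin{equation}\label{e:N'}
rN'\geq-\frac{|E_2|}{6H}-N\frac{|E_1|}H .
\end{equation}

Consider the largest interval $(\bar r,r_\Lambda]\subset[r_*,r_\Lambda]$ on which $H>0$, $N\leq2$ and $rH'\leq(m+9)H$. For $r$ in this interval, and for $r=r_\Lambda$, the bound on $H'$ holds on all of $[r,1]$. With \eqref{e:height} this gives
\[
r^{m+6}\eta^2\leq CH(4\Lambda r)\leq C(4\Lambda)^{m+9}H(r).
\]
So \eqref{e:H'} and \eqref{e:N'} become
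\[
\Big|\frac{rH'}H-(m+4)-2N\Big|\leq C\eta^2,\qquad rN'\geq-C\eta^\gamma .
\]
If $\eta_1$ is small, integration gives $N\leq\frac{25}{16}+C\eta_1\leq\frac{13}8$. Then $rH'/H\leq m+4+\frac72$, and $H$ cannot vanish at $\bar r$. These bounds are strictly better than those defining the interval, so $\bar r=r_*$ by continuity.
\end{proof}

\section{Persistence of the branch point}

By \eqref{e:height} and Lemma \ref{l:limit}(b), there is $K_0=K_0(m,n)$ with the following property. Suppose that $(T_k,h_k)\to u$ over $B_{4\Lambda}$, and that $d(u,\psi)\leq1$ on $B_{3\Lambda}$ for some $\psi\in\cH_{15/8}$. Then $|y|\leq K_0h_k$ on $\spt T_k\cap\bC_\Lambda$ for large $k$.

\begin{definition}\label{d:close}
The pair $(T,h)$ is \emph{$\eps$-close} to $\psi$ if $T$ is $(K_0h/\Lambda)$-flat in $\bC_\Lambda$ and
\[
\|d(u_T/h,\psi)\|_{L^2(B_2)}\leq\eps .
\]
\end{definition}

\begin{proposition}[Passing to a smaller scale]\label{p:step}
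For every $\lambda\in(0,1/8]$ there are $\eps,\theta,h_*\in(0,\lambda]$ with the following property. Let $h\leq h_*$, and let $(T,h)$ be $\eps$-close to an element of $\cH_{7/4}$. Then there are a frame $F=((x_0,y_0),R,s)$, a number $h'\in(0,h/2]$ and a map $\psi'\in\cH_{15/8}$ such that:
\begin{enumerate}[(i)]
\item $|x_0|\leq\lambda$, $|y_0|\leq\lambda h$, $|R-\mathrm{Id}|\leq\lambda h$ and $\theta\leq s\leq\lambda$;
\item $(T_F,h')$ is $\eps$-close to $\psi'$;
\item $\deg\psi'\leq N_{T_F}(1)+1/8$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of $\eps$.} Let $u=(g,v)$ be Dir-minimizing in $B_4$, with $|u|\leq K_0$, and at distance at most $\eps$ from $\cH_{7/4}$ in $L^2(B_2)$. We claim that, if $\eps$ is small, there is $\rho\in(0,\lambda]$ such that
\begin{equation}\label{e:good}
|g|+|Dg|\leq\lambda\ \text{ and }\ I_v(\cdot,1)\leq\tfrac{15}8\ \text{ on }B_\rho,\qquad B_\rho\text{ contains a cycle of charge one.}
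\end{equation}
Indeed, a sequence of such maps with $\eps\to0$ subconverges in $B_2$ to some $\psi\in\cH_{7/4}$. The averages then tend to $0$ in $C^1_{loc}(B_2)$. The frequencies converge, and $I_\psi(\cdot,1)\leq7/4$. The sphere of radius $\rho/2$ in $V^\perp$ keeps its charge. This proves the claim, and we fix such an $\eps\leq\lambda$.

\emph{Choice of $\theta$ and $h_*$.} If no choice works, there are pairs $(T_k,h_k)$, with $h_k\to0$, for which the conclusion fails with $\theta=1/k$. By Lemma \ref{l:limit}(a) and the compactness of $\cH_{7/4}$, a subsequence converges to a map $u=(g,v)$ as above. Theorem \ref{t:linear} gives $x_j\in B_\rho$ and $s_j\to0$ with $v_{x_j,s_j}\to\psi'\in\cH_{15/8}$.

Put $M_j=\sup_{B_{s_j}(x_j)}|v|$. Since $\psi'$ is charged, $\Sigma(v)$ meets $\overline B_{s_j}(x_j)$ for large $j$. By \eqref{e:good} and Theorem \ref{t:known}(ii),
\[
c\,s_j^{15/8}\leq M_j\leq C\,s_j^{1+\kappa}.
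\]
The upper bound gives $M_j/s_j\to0$. The lower bound shows that the quadratic remainder of $g$ is negligible. Thus
\[
u_j(x):=M_j^{-1}\big(u(x_j+s_jx)-g(x_j)-s_jDg(x_j)x\big)\to\psi'(x)
\]
locally uniformly.

Fix $j$ so large that $s_j\leq\lambda$, $M_j/s_j\leq1/2$ and $B_{4\Lambda s_j}(x_j)\subset B_2$. We also require that $d(u_j,\psi')\leq1$ on $B_{3\Lambda}$, that $\|d(u_j,\psi')\|_{L^2(B_2)}<\eps$, and that the last quotient in \eqref{e:Nlimit}, for $u_j$ and $r=1$, exceeds $\deg\psi'-1/8$.

Let $A$ be the antisymmetric matrix with zero diagonal blocks and $A_{21}=-Dg(x_j)$. Set
\[
F_k=\big((x_j,h_kg(x_j)),\,e^{h_kA},\,s_j\big),\qquad h_k'=h_kM_j/s_j .
\]
By Lemma \ref{l:limit}(c), $((T_k)_{F_k},h_k')\to u_j$ over $B_{4\Lambda}$. So (i), (ii) and (iii) hold for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
\emph{Constants.} There is $\eps_1>0$ with the following property. Let $h\leq\eps_1$, and let $(T,h)$ be $\eps_1$-close to an element of $\cH_{3/2}$. Then \eqref{e:top} holds for $T_F$ whenever $F=((x_0,y_0),R,1)$ satisfies
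\begin{equation}\label{e:smallframe}
|x_0|\leq\eps_1,\qquad|y_0|+|R-\mathrm{Id}|\leq\eps_1h .
\end{equation}
Indeed, along a sequence with $\eps_1\to0$, the pairs $(T_F,h)$ subconverge over $B_2$ to an element of $\cH_{3/2}$, by Lemma \ref{l:limit}(c). Then \eqref{e:Nlimit} applies.

Take $\lambda=\min\{\eps_1/4,r_\Lambda\}$, and let $\eps,\theta,h_*$ be given by Proposition \ref{p:step}. We choose $\bar h\leq h_*$ below.

\emph{Induction.} We construct frames $F_k=(q_k,R_k,r_k)$ and numbers $h_k$ such that $(T_{F_k},h_k)$ is $\eps$-close to some $\psi_k\in\cH_{7/4}$. We start with the identity frame and $h_0=h$. Given the data up to index $k-1$, we apply Proposition \ref{p:step} to $T_{F_{k-1}}$ and compose the frames. This yields $F_k$, $h_k$ and $\psi_k\in\cH_{15/8}$. We must show that $\deg\psi_k\leq7/4$.

At each step, $h_{i+1}\leq h_i/2$ and $\theta\leq r_{i+1}/r_i\leq\lambda$. Let $j<k$, and let $(x_0,y_0)$ and $R$ be the center and the rotation of $F_k$ in the coordinates of $F_j$. Summing geometric series in Proposition \ref{p:step}(i) gives
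\begin{equation}\label{e:drift}
|x_0|\leq4\lambda,\qquad|y_0|+|R-\mathrm{Id}|\leq4\lambda h_j .
\end{equation}

Let $S=T_{(q_k,R_k,1)}$. The case $j=0$ of \eqref{e:drift} implies \eqref{e:smallframe}, so $S$ satisfies \eqref{e:top}. Now let $r\in[r_{j+1},r_j]$ with $j<k$. If $\bar h$ is small in terms of $\theta$, then Lemma \ref{l:flat}, applied in the frame $F_j$, shows that $S$ is flat in $\bC_r$ with
\begin{equation}\label{e:decay}
\eta(r)\leq C\theta^{-1}2^{-j}h .
\end{equation}
In particular
\[
\int_{r_k}^1\eta(r)^\gamma\frac{dr}r\leq\log(1/\theta)\sum_{j\geq0}\big(C\theta^{-1}2^{-j}\bar h\big)^\gamma .
\]
We fix $\bar h$, independently of $k$, so that Proposition \ref{p:frequency} applies to $S$ with $r_*=r_k$. It gives $N_{T_{F_k}}(1)=N_S(r_k)\leq13/8$. By Proposition \ref{p:step}(iii), $\deg\psi_k\leq7/4$. This closes the induction.

\emph{Conclusion.} By \eqref{e:drift}, the centers $q_k$ converge to a point $q\in\bC_1$, and the rotations $R_k$ converge to a rotation $R$. For $S=T_{(q,R,1)}$, the estimate \eqref{e:decay} holds at all scales. Since $r_{j+1}\geq\theta^{j+1}$, we get
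\[
\eta(r)\leq Cr^\beta,\qquad\beta=\frac{\log2}{\log(1/\theta)}.
\]
So $q\in\spt T$, the tangent cone at $q$ is $2\a{\pi}$ with $\pi=R^{-1}(\RR^m\times\{0\})$, and the upper bound in \eqref{e:rates} holds.

Proposition \ref{p:frequency} applies to $S$ for every $r_*>0$. It gives $H(r)\geq c\,r^{m+4+7/2}$. On the other hand, $H(r)\leq Cr^{m+4}\sup_{\spt S\cap\bC_r}|y|^2$. This proves the lower bound in \eqref{e:rates}.

Finally, suppose that near $q$ the support of $T$ is a finite union of smooth $m$-dimensional submanifolds. By the upper bound, those containing $q$ are tangent to $\pi$ there. The supremum in \eqref{e:rates} is then $O(r^2)$, which contradicts the lower bound.
\end{proof}

\part{Construction of the example}

\section{Construction}

Write $x=(z,t,x'')\in\mathbb C\times\RR\times\RR^{m-3}$, and regard $\mathbb C$ as a subspace of $\RR^n$. Let $\DD$ be the unit disk, and let $Q=\DD\times(-1,1)^{m-2}$. Define $\varphi:\RR^m\to X$ by
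\[
\varphi(z,t,x'')=\pm t\sqrt z\ \in\ \begin{cases}X^+&\text{if }t\geq0,\\X^-&\text{if }t\leq0.\end{cases}
\]

\subsection{The linear model}

\begin{lemma}\label{l:model}
Let $u\in W^{1,2}(Q;\RR^n\times X)$ have the same trace as $\varphi$ on the faces $\{|z|=1\}$ and $\{t=\pm1\}$. Then $\int_Q|Du|^2\geq\int_Q|D\varphi|^2$, with equality only if $u=\varphi$. Moreover, a positive multiple $\psi_0$ of $\varphi$ belongs to $\cH_{3/2}$.
\end{lemma}

\begin{proof}
Write $u=(g,v)$. We bound the $z$-derivatives and the $t$-derivative separately.

Consider almost any disk $\DD\times\{(t,x'')\}$ with $t>0$. On it, $v^+$ is an ordinary two-valued function with boundary values $\pm t\sqrt z$. The function $\pm\sqrt z$ is Dir-minimizing \cite{Alm,Sp}. Using $v^-$ in the same way for $t<0$, we obtain $\int_Q|D_zv|^2\geq\int_Q|D_z\varphi|^2$.

On almost every segment in the $t$-direction, the function $\sigma=|v^+|-|v^-|$ goes from $-|z|^{1/2}$ to $|z|^{1/2}$. Hence
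\[
\int_{-1}^1|\partial_tv|^2\geq\int_{-1}^1|\partial_t\sigma|^2\geq2|z|=\int_{-1}^1|\partial_t\varphi|^2 .
\]
This proves the inequality. Equality forces $g=0$ and $\sigma=t|z|^{1/2}$. It also forces $v/|v|$ to be constant on each half of almost every segment. Thus $u=\varphi$.

By homogeneity, $\varphi$ is a minimizer in $\RR^m$ of degree $3/2$. Its interface is $\{t=0\}$, and its frequency there is $1$ unless $z=0$. So $\Sigma(\varphi)=\{z=0,\ t=0\}$ and $Z^+(\varphi)=\{z=0,\ t>0\}$. Cut the unit sphere of the $(z,t)$-space along $\{t=1/2\}$. The upper part lies in $U_1$, the lower part lies in $U_2$, and $\sqrt z$ changes sign along the cut. So this sphere has charge one.
\end{proof}

\subsection{The boundary data}
For small $\delta>0$, let $G_\delta$ be the graph of $\delta\varphi$ over $Q$. Each of its sheets is conformal in $z$. If $a$ is the conformal factor of a sheet and $b$ is the length of its $t$-derivative, its area element is
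\[
\big((1+a^2)^2+(1+a^2)b^2\big)^{1/2}\leq1+a^2+b^2/2.
\]
Therefore
\begin{equation}\label{e:competitor}
\bM(G_\delta)\leq2|Q|+\delta^2\int_Q|D\varphi|^2 .
\end{equation}
Put
\[
\Gamma_\delta=\partial\big(G_\delta+4\a{Q\cap\{t<0\}}\big),\qquad O_\delta=\{\dist(x,\partial Q)<\delta,\ |y|<2\delta\}.
\]
The contributions of the face $\{t=0\}$ cancel. So $\Gamma_\delta$ is an integral cycle supported in $O_\delta$, and $\Gamma_\delta\equiv\partial G_\delta$.

Let $\mathcal U_\delta$ be the set of smooth, closed, embedded, oriented $(m-1)$-submanifolds $\Gamma\subset O_\delta$ such that
\[
\a{\Gamma}=\Gamma_\delta+\partial W
\]
for some integral current $W$ supported in $O_\delta$ with $\bM(W)<\delta^3$.

\begin{lemma}
The set $\mathcal U_\delta$ is nonempty and $C^1$-open.
\end{lemma}

\begin{proof}
Openness follows from the homotopy formula. Choose a smooth convex body $Q'\subset Q$ such that $(\overline Q\setminus\operatorname{int}Q')\times\{0\}\subset O_\delta$. Contracting the $y$ variable, we see that $\Gamma_\delta=2\,\partial\a{Q'}+\partial Y$ for an integral current $Y$ supported in $O_\delta$.

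In the following steps we change this cycle only by boundaries of currents in $O_\delta$ with arbitrarily small mass. By the deformation theorem, we may take $Y$ polyhedral. By Vitali's covering theorem, we may then take $Y$ to be a finite sum of round $m$-disks with integer multiplicities, whose closures are disjoint from each other and from $\partial Q'\times\{0\}$. The cycle is now a sum of disjoint smooth spheres with multiplicities, each contained in an $m$-plane. We replace a sphere of multiplicity $k$ by $|k|$ distinct small translates, in a direction normal to its plane. The result belongs to $\mathcal U_\delta$.
\end{proof}

\begin{proposition}\label{p:convergence}
Let $\delta_k\to0$ and $\Gamma_k\in\mathcal U_{\delta_k}$. Let $T_k$ minimize the mass mod $4$ among currents with boundary $\a{\Gamma_k}$. Then $(T_k,\delta_k)$ is a blowup sequence over $Q$, and it converges to $\varphi$.
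\end{proposition}

\begin{proof}
Write $\a{\Gamma_k}=\Gamma_{\delta_k}+\partial W_k$, and let $T_k'\equiv T_k-W_k$. Then $\partial T_k'\equiv\partial G_{\delta_k}$, so $\bp_\sharp T_k'\equiv2\a{Q}$. Over any compact subset of $Q$ we have $T_k'=T_k$ for large $k$. Comparing $T_k$ with $G_{\delta_k}+W_k$ and using \eqref{e:competitor}, we get
\begin{equation}\label{e:excess}
\bM(T_k')-2|Q|\leq\delta_k^2\int_Q|D\varphi|^2+2\delta_k^3 .
\end{equation}
The measure $\bp_\sharp\|T_k'\|$ is at least twice the Lebesgue measure on $Q$. So \eqref{e:excess} also bounds the mass excess over every open subset of $Q$. By the convex hull property, $|y|\leq2\delta_k$ on $\spt T_k$. Hence $(T_k,\delta_k)$ is a blowup sequence.

By Lemma \ref{l:limit}(a), every subsequential limit $u$ is bounded and satisfies $\int_Q|Du|^2\leq\int_Q|D\varphi|^2$. In view of Lemma \ref{l:model}, it remains to identify the trace of $u$.

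For $a,b\in\RR^n\times X$, let $\mathbb F(a,b)$ be the least mass of a $1$-chain in $\RR^n$ whose boundary is congruent to $\a{a}-\a{b}$. This is a metric, it is homogeneous under dilations, and $\mathbb F\leq Cd$.

Consider the lines $\ell\subset\RR^m$ which meet $Q$ and are parallel to the $t$-axis. Let $S_{k,\ell}$ be the one-dimensional slice of $T_k'$ over $\ell$. It projects to $2\a{\ell\cap Q}$ mod $4$, so
\[
a_k(\ell):=\bM(S_{k,\ell})-2\,|\ell\cap Q|\geq0 .
\]
By \eqref{e:excess} and the slicing inequality, $\int a_k(\ell)\,d\ell\leq C\delta_k^2$. If $\alpha\in[0,\pi/2]$ is the angle between $S_{k,\ell}$ and $\ell$, then
\[
\int\sin^2\alpha\,d\|S_{k,\ell}\|\leq2\int(1-\cos\alpha)\,d\|S_{k,\ell}\|\leq2a_k(\ell).
\]

Let $\xi$ be an endpoint of $\ell\cap Q$, and cut $S_{k,\ell}$ over a point $x\in\ell\cap Q$. The part on the side of $\xi$ has mass at most $2|x-\xi|+a_k(\ell)$. Up to sign, its boundary is the difference between $\a{\delta_k\varphi(\xi)}$, placed over $\xi$, and the slice over $x$. We project this part to $\RR^n$ and use the Cauchy--Schwarz inequality. Whenever the slice over $x$ is $\a{u_{T_k}(x)}$, we obtain
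\[
\mathbb F\big(u_{T_k}(x)/\delta_k,\varphi(\xi)\big)^2\leq\big(2|x-\xi|+a_k(\ell)\big)\,\frac{2a_k(\ell)}{\delta_k^2}.
\]

Pass to a subsequence such that, for almost every $x$, the slices eventually have this form and $u_{T_k}(x)/\delta_k\to u(x)$. This is possible by Theorem \ref{t:approx}(ii). By Fatou's lemma, $\liminf_ka_k(\ell)/\delta_k^2<\infty$ for almost every $\ell$. For such $\ell$ and almost every $x\in\ell\cap Q$,
\[
\mathbb F(u(x),\varphi(\xi))^2\leq C(\ell)\,|x-\xi| .
\]
The trace of a $W^{1,2}$ map is its limit along almost every line. So $u=\varphi$ on the faces $\{t=\pm1\}$. The same argument, with lines parallel to the $\operatorname{Re}z$-axis, applies to the face $\{|z|=1\}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}]
We claim that $\mathcal U=\mathcal U_\delta$ has the required property when $\delta$ is small enough. Otherwise there are $\delta_k\to0$, $\Gamma_k\in\mathcal U_{\delta_k}$ and minimizers $T_k$ for which the conclusion fails.

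Let $F=(0,\mathrm{Id},r_\Lambda)$. By Proposition \ref{p:convergence} and Lemma \ref{l:limit}(c), there is a constant $c>0$ such that $((T_k)_F,c\delta_k)\to\psi_0$ over $B_{4\Lambda}$. Let $\eps$ and $\bar h$ be as in Theorem \ref{t:criterion}. For large $k$ we have $c\delta_k\leq\bar h$, and this pair is $\eps$-close to $\psi_0\in\cH_{3/2}$. So $T_k$ has an essential flat singularity in $\bC_{r_\Lambda}$, with a unique tangent cone and the bounds \eqref{e:rates}. The cylinder $\bC_{r_\Lambda}$ is disjoint from $\Gamma_k$, so this contradicts the choice of $T_k$.
\end{proof}

\end{document}
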